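\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathcal T}
\newcommand{\bdy}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\intr}{\operatorname{int}}

\begin{document}

\title[Normal surfaces and Heegaard genus]{Retriangulating along normal surfaces and the Heegaard genus of $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A normal surface of fixed genus in a triangulation with $n$ tetrahedra can have arbitrarily many normal disks. It is shown that every two-sided normal surface is nevertheless a subcomplex of another triangulation, whose size is polynomial in $n$ and the Betti numbers of the surface. No condition is placed on the triangulation or on the manifold. It follows that there is an algorithm to compute the Heegaard genus of every compact, orientable $3$--manifold and the tunnel number of every link. It also follows that an irreducible, $\bdy$--irreducible $3$--manifold has at most $\exp((n+g)^{O(1)})$ Heegaard surfaces of genus $g$ up to homeomorphism, which is an effective form of Waldhausen's conjecture.
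\end{abstract}

\maketitle

\section{Introduction}

This paper is about the normal tori and annuli that obstruct finiteness arguments in normal surface theory. Adding them to a normal surface does not change its Euler characteristic, so one triangulation can carry infinitely many normal surfaces of one topological type. Jaco and Rubinstein control surfaces of nonnegative Euler characteristic by modifying the triangulation beforehand. In \cite{JR-0eff} they remove the nontrivial normal spheres and disks. In \cite{JR-ann} they remove the nontrivial incompressible normal annuli from a triangulation of an irreducible, $\bdy$--irreducible, an-annular manifold, and they deduce that surfaces of bounded Euler characteristic have finitely many boundary slopes. No modification of this kind can remove an essential torus or annulus. Here we modify the triangulation after the surface is given, and show that a triangulation of polynomial size always suffices.

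The best known problems in which this obstruction appears concern Heegaard splittings. Waldhausen \cite{Wal-problems} conjectured that a closed $3$--manifold has finitely many splittings of each genus up to homeomorphism. Johannson \cite{Joh-bull, Joh-book} proved finiteness for Haken manifolds, and gave an algorithm for the Heegaard genus of a class of them. Li \cite{Li-wald} proved finiteness for non-Haken manifolds using measured laminations. Lackenby \cite{Lac-genus} computes the Heegaard genus of simple manifolds with nonempty boundary, and hence the tunnel number of hyperbolic links. Li \cite{Li-alg} computes the Heegaard genus of closed, irreducible, atoroidal manifolds. Bachman, Derby-Talbot and Sedgwick \cite{BDS} show that the problem is NP-hard. We know of no earlier algorithm that accepts every $3$--manifold, or every knot.

Section 2 fixes notation and states the results we quote. In Section 3 we prove the retriangulation theorem. Here $\beta(S)$ is the sum of the $\Z_2$ Betti numbers of $S$.

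\vspace{.125in}
\noindent{\bf Theorem \ref{thm:small}.} \emph{Suppose $S$ is a two-sided normal surface in a triangulation of the compact $3$--manifold $M$ with $n$ tetrahedra. Then $S$ is a subcomplex of a triangulation of $M$ with $O((n+\beta(S))^4)$ tetrahedra.}
\vspace{.125in}

The complement of a normal surface consists of boundedly many cells together with an $I$--bundle. This goes back to Kneser, and it underlies the crushing of \cite{JR-0eff} and the parallelity bundles of \cite{Lac-comp, LS, Bar}. It bounds the complexity of the complement, but it says nothing about the map gluing the two sides of the surface together. The new step is a bound for this map. We cut the $I$--bundle along shortest paths, in a metric for which the two ends of the bundle are isometric. The paths may be arbitrarily long, but those coming from the two sides of the surface cross only polynomially often. The cutting uses the greedy method of Erickson and Whittlesey \cite{EW}, and the crossing bound uses the classical exchange and roundoff argument, as in \cite{FHS}.

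Section 4 contains the main result.

\vspace{.125in}
\noindent{\bf Theorem \ref{thm:main}.} \emph{There is an algorithm that computes the Heegaard genus of any compact, connected, orientable $3$--manifold, for any prescribed partition of its boundary components. In particular, there is an algorithm that computes the tunnel number of any link.}
\vspace{.125in}

Theorem \ref{thm:wald} in the same section bounds the number of Heegaard surfaces of genus $g$ by the exponential of a polynomial in $n$ and $g$. This gives a short, effective proof of Waldhausen's conjecture for irreducible manifolds. In Section 5 we give a similar bound for essential surfaces, and we show that the finiteness of boundary slopes for normal surfaces in \cite{JR-ann} holds in every triangulation of the manifolds considered there.

\section{Normal surfaces and Heegaard surfaces}

Triangulations are pseudo-simplicial, as in \cite{JR-0eff}: they are obtained from finitely many tetrahedra by pairing faces. All constants implied by $O(\cdot)$ are absolute. For a compact surface $S$ we set $\beta(S)=\dim H_*(S;\Z_2)$. This bounds $|\chi(S)|$. It also bounds the number of closed components of $S$ plus the number of components of $\bdy S$.

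\subsection{Normal surfaces}
Normal surfaces are properly embedded and may be disconnected. Suppose $S$ is normal with respect to $\T$. It cuts each tetrahedron into \emph{blocks}, each face into \emph{plates}, and each edge into \emph{segments}. We regard blocks as lying in the tetrahedra before the faces are paired, so that each block is a ball. A block is \emph{parallel} if it lies between two adjacent normal disks of the same type. A tetrahedron has at most six blocks that are not parallel. The boundary of any block contains at most four normal disks and at most four plates.

We use Haken's normalization theorem \cite{Hak-normal} in the following form. In an irreducible, $\bdy$--irreducible $3$--manifold, a two-sided, incompressible, $\bdy$--incompressible surface with no sphere or disk components is isotopic to a normal surface in any triangulation.

\subsection{Heegaard surfaces}\label{sec:heeg}
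Suppose $M$ is compact, connected and orientable. Spheres in $\bdy M$ are always capped off with balls. Suppose the components of $\bdy M$ are partitioned as $\bdy_1M\cup\bdy_2M$, where either part may be empty. A \emph{Heegaard surface} for this partition cuts $M$ into two compression bodies with negative boundaries $\bdy_1M$ and $\bdy_2M$. The \emph{Heegaard genus} for the partition is the least genus of such a surface. If $M$ is a link exterior and $\bdy_2M=\emptyset$, it is one more than the tunnel number.

A Heegaard surface is \emph{irreducible} if no essential curve in it bounds disks on both sides. It is \emph{strongly irreducible} if every compressing disk on one side meets every compressing disk on the other. By \cite{Wal-S3}, in an irreducible manifold every Heegaard surface is obtained from an irreducible one by stabilizations, and the result of a stabilization is unique up to isotopy.

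A \emph{generalized Heegaard splitting} is a sequence of disjoint, closed, possibly disconnected surfaces
\[
F_0=\bdy_1M,\ S_1,\ F_1,\ \ldots,\ F_{k-1},\ S_k,\ F_k=\bdy_2M
\]
that cut $M$, in this order, into unions of compression bodies. Each $S_i$ is the positive boundary on both of its sides, and the $F_i$ are the negative boundaries. The $S_i$ are the \emph{thick levels}, and $F_1,\ldots,F_{k-1}$ are the \emph{thin levels}. We require that no level have a sphere component. Such a splitting can be \emph{amalgamated} to a Heegaard surface $\Sigma$ for the same partition. The surface $\Sigma$ is well defined up to isotopy, and
\begin{equation}\label{eq:amalg}
\chi(\Sigma)=\sum_{i=1}^{k}\chi(S_i)-\sum_{i=1}^{k-1}\chi(F_i).
\end{equation}
See \cite[Section 3]{Lac-genus} for these facts.

The next result is the untelescoping theorem of Scharlemann and Thompson \cite{ST}, which builds on \cite{CG}; see also \cite{SSS, Lac-genus}.

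\begin{thm}\label{thm:ST}
Suppose $M\neq S^3$ is irreducible and $\bdy$--irreducible, and $\Sigma$ is an irreducible Heegaard surface of genus $g$. Then $\Sigma$ is the amalgamation of a generalized Heegaard splitting with the following properties.
\begin{enumerate}
\item[(i)] The thin levels are incompressible.
\item[(ii)] In each component of $M$ cut along the thin levels, the thick level is either a strongly irreducible Heegaard surface or the middle level of a product.
\item[(iii)] The sum of $\beta$ over all levels is $O(g^2)$.
\end{enumerate}
\end{thm}

Property (iii) is a count. Untelescoping reorders the $O(g)$ handles of the splitting, so there are $O(g)$ levels. Each level is obtained from $\Sigma$ by compressions and has no sphere components, so it has $\beta\le 4g$.

\begin{thm}\label{thm:RS}
Suppose $\T$ is a simplicial triangulation of a compact, orientable, irreducible $3$--manifold. Then any strongly irreducible Heegaard surface is isotopic to a surface that is normal in the barycentric subdivision of $\T$.
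\end{thm}

Indeed, Rubinstein \cite{Rub} and Stocking \cite{Sto} isotope the surface to be almost normal in $\T$, and an almost normal surface can be isotoped to be normal in the barycentric subdivision \cite[Section 3]{LS}.

Finally, we use the solution of the homeomorphism problem, which rests on geometrization; see \cite{Mat, Kup, Lac-survey}.

\begin{thm}\label{thm:homeo}
There is an algorithm to decide whether two triangulated, compact, orientable $3$--manifolds are homeomorphic.
\end{thm}

\section{Basics of retriangulating along a normal surface}

Throughout this section, $\T$ is a triangulation of a compact, possibly disconnected $3$--manifold $M$ with $n$ tetrahedra, and $S$ is a two-sided normal surface. We label the two sides of $S$ by $+$ and $-$, and we set
\[
N=n+\beta(S).
\]

\subsection{A metric on a normal surface}
Choose $\ell$ so large that the regular hyperbolic triangle and the regular hyperbolic quadrilateral with side length $\ell$ have angles less than $\pi/(3n)$. Identify each normal disk of $S$ with one of these two polygons, so that the gluings along normal arcs are isometries. An edge of $\T$ has degree at most $6n$. Hence $S$ becomes a hyperbolic cone surface in which \emph{every interior cone angle is less than $2\pi$}. The midpoint of a side of a normal disk divides that side into two \emph{half-sides}.

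\begin{defn}
Suppose $U$ is an open subset of the interior of such a cone surface. An open arc $\alpha\subset U$ is \emph{taut in $U$} if every compact subarc of $\alpha$ is a shortest path in $U$ between its endpoints.
\end{defn}

If $\alpha$ is taut in $U$ and $U'$ is open with $\alpha\subset U'\subset U$, then $\alpha$ is taut in $U'$.

\begin{lem}\label{lem:halfside}
An open half-side that is not in $\bdy S$ is taut in $\intr S$.
\end{lem}

\begin{proof}
On each of the two polygons, let $f$ be the minimum of $\ell/2$ and the distance to the nearest vertex. Distinct vertices of either polygon are at distance at least $\ell$. So along a side, $f$ is the distance to the nearer endpoint of that side. These functions therefore fit together to give a $1$--Lipschitz function on $S$. It changes at unit speed along every half-side.
\end{proof}

\begin{lem}\label{lem:exchange}
If the open arcs $\alpha$ and $\alpha'$ are both taut in $U$, then $\alpha\cap\alpha'$ is connected or empty.
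\end{lem}

\begin{proof}
A path in $U$ can be shortened in $U$ near a corner, and also near a cone point in its interior, because the cone angles are less than $2\pi$. So a shortest path in $U$ is a geodesic with no cone point in its interior.

Suppose $p\neq q$ lie in $\alpha\cap\alpha'$. The subarcs $\alpha[p,q]$ and $\alpha'[p,q]$ have the same length. Take a compact subarc of $\alpha$ containing $\alpha[p,q]$ in its interior, and replace $\alpha[p,q]$ by $\alpha'[p,q]$. The result is again a shortest path in $U$, so it has no corner at $p$. Hence $\alpha[p,q]$ and $\alpha'[p,q]$ are geodesics of equal length leaving $p$ in the same direction, and they coincide.
\end{proof}

\subsection{The product region}
Mark one normal disk in each closed component of $S$. For each component of $\bdy S$, mark one normal disk having a side in that component. Call a block a \emph{gut block} if it is not parallel, or if its boundary contains a marked disk. Call every other block a \emph{product block}. There are at most $6n+2\beta(S)\le 6N$ gut blocks.

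Give each product block the structure of a polygon times an interval, so that the induced map between its two normal disks is the isometry matching vertices on the same segment. We choose these structures first on the plates and then on the blocks, so that they agree wherever two product blocks share a plate.

Gluing the product blocks along the plates they share gives an $I$--bundle $P$ over a compact surface $R$. The surface $R$ is tiled by copies of the two hyperbolic polygons, and its interior cone angles are cone angles of $S$. The $\bdy I$--subbundle of $P$ is a locally isometric double cover $\widetilde R$ of $R$. For $\ve=\pm$, let
\[
U_\ve=S\setminus\big(\bdy S\,\cup\,\{\text{closed normal disks facing a gut block on side }\ve\}\big).
\]
Then the interior of $\widetilde R$ is the disjoint union of $U_+$ and $U_-$.

\begin{lem}\label{lem:size}
Every component of $R$ has nonempty boundary. The boundary of $R$ is a union of $O(N)$ sides, over which lie plates of gut blocks, and $O(N)$ arcs, over which lie strips in $\bdy M$. Furthermore, $\dim H_1(R,\bdy R;\Z_2)=O(N)$.
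\end{lem}

\begin{proof}
Over a side in $\bdy R$ lies either a plate of a gut block or a plate in $\bdy M$. There are at most $24N$ sides of the first kind.

A closed component of $R$ would give a closed component of $S$ facing only product blocks on one side. A component of $\bdy R$ with no side of the first kind would give a component of $\bdy S$ all of whose normal disks face product blocks on one side. The marked disks exclude both possibilities. So the sides of the second kind form at most $24N$ arcs, and $R$ has at most $24N$ components.

Each $U_\ve$ is obtained from $S$ by deleting $\bdy S$ and at most $24N$ closed normal disks. Hence $\chi(U_\ve)=\chi(S)+O(N)$, and $2\chi(R)=\chi(U_+)+\chi(U_-)=O(N)$. By duality, $\dim H_1(R,\bdy R;\Z_2)$ is the number of components of $R$ minus $\chi(R)$.
\end{proof}

\begin{lem}\label{lem:cut}
There are $O(N)$ paths in $R$, each a shortest path from some interior point to $\bdy R$, whose union $\Lambda$ has the following property. The set $\bdy R\cup\Lambda$ is a graph with $O(N^2)$ vertices and edges, and every component of its complement is an open disk.
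\end{lem}

\begin{proof}
We choose a basis $a_1,a_2,\ldots$ of $H_1(R,\bdy R;\Z_2)$ one element at a time. This group is generated by paths with both endpoints in $\bdy R$. Among such paths whose class is not in the span of $a_1,\ldots,a_{j-1}$, let $a_j$ be a shortest one; it exists by compactness.

Write $a_j=a'a''$, where $a'$ and $a''$ have equal length and meet at the point $m$. Suppose there were a path $\delta$ from $m$ to $\bdy R$ shorter than $a'$. Then $a'\delta$ and $\delta^{-1}a''$ would both be shorter than $a_j$, and their classes would add up to that of $a_j$. One of them would lie outside the span, a contradiction. So both halves of $a_j$ are shortest paths from $m$ to $\bdy R$.

Let $\Lambda$ be the union of all these halves. By Lemma \ref{lem:size} there are $O(N)$ of them. With its endpoints removed, each is taut in $\intr R$. By Lemma \ref{lem:exchange}, $\bdy R\cup\Lambda$ is a graph with $O(N^2)$ vertices and edges. Here we take as vertices the endpoints of the sides and arcs in Lemma \ref{lem:size}, the endpoints of the paths, and the endpoints of their pairwise intersections.

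The map $H_1(\bdy R\cup\Lambda,\bdy R;\Z_2)\to H_1(R,\bdy R;\Z_2)$ is onto, and every point of $\Lambda$ is joined to $\bdy R$ within $\Lambda$. The exact sequence of the triple gives $H_1(R,\bdy R\cup\Lambda;\Z_2)=0$. By duality, the complement of $\bdy R\cup\Lambda$ has trivial first cohomology with $\Z_2$ coefficients. It has no closed components, so it is a union of open disks.
\end{proof}

\subsection{The new triangulation}

\begin{thm}\label{thm:small}
Suppose $S$ is a two-sided normal surface in a triangulation $\T$ of the compact $3$--manifold $M$ with $n$ tetrahedra. Then $S$ is a subcomplex of a triangulation $\T'$ of $M$ with $O((n+\beta(S))^4)$ tetrahedra. If $S$ is closed, then $\T'$ can be chosen to agree with $\T$ on $\bdy M$.
\end{thm}

\begin{proof}
Each path of Lemma \ref{lem:cut} has two lifts to $\widetilde R$. We regard the lifts as paths in $S$ and call them \emph{tracks}. There are $O(N)$ tracks. With its endpoints removed, each track lies in one of the sets $U_\ve$. It is taut there, because a shorter path in $U_\ve$ would project to a shorter path in $\intr R$.

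For $\ve=\pm$, let $G_\ve$ be the union of $\bdy S$ and the sides of the normal disks that face a gut block on side $\ve$. Let $\Theta_\ve$ be the union of $G_\ve$ and the tracks in $U_\ve$. Set
\[
G=G_+\cup G_-,\qquad \Theta=\Theta_+\cup\Theta_-.
\]
Thus $G$ is the union of $\bdy S$ and $O(N)$ sides.

\smallskip
\emph{The graph $\Theta$ has $O(N^4)$ vertices and edges.}
Let $\gamma$ be an open track in $U_\ve$. Since $U_\ve$ is a union of open cells of $S$, an open half-side is either disjoint from $U_\ve$ or contained in it. In the second case it is taut in $U_\ve$ by Lemma \ref{lem:halfside}, so it meets $\gamma$ in a connected set by Lemma \ref{lem:exchange}. Hence $\gamma\cap G$ has $O(N)$ components, and $\gamma\setminus G$ consists of $O(N)$ open arcs. Call these arcs \emph{pieces}. There are $O(N^2)$ pieces in all.

A piece of $\gamma$ lies in a component $\Phi$ of $S\setminus G$. The frontier of $U_\ve$ lies in $G$, so $\Phi\subset U_\ve$. Hence the piece is taut in $\Phi$. This conclusion does not depend on the side $\ve$ from which the piece came. By Lemma \ref{lem:exchange}, any two pieces meet in a connected set, possibly empty.

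Take as vertices of $\Theta$:
\begin{itemize}
\item[-] the endpoints of the $O(N)$ sides in $G$;
\item[-] the lifts of the vertices of $\bdy R\cup\Lambda$;
\item[-] the endpoints of the pieces, and the endpoints of the intersections of pairs of pieces.
\end{itemize}
Each piece contains $O(N^2)$ of these vertices, and so does $G$. The claim follows.

\smallskip
\emph{Every component of $S\setminus\Theta$ is an open disk.}
A component of $S\setminus\Theta_\ve$ is either the interior of a normal disk facing a gut block on side $\ve$, or a lift of a component of $R\setminus(\bdy R\cup\Lambda)$. By Lemma \ref{lem:cut} it is an open disk. Therefore $\Theta_\ve$ meets each component of $S$ in a connected graph. Both $\Theta_+$ and $\Theta_-$ contain the boundaries of the marked disks, so $\Theta$ also meets each component of $S$ in a connected graph.

A simple closed curve in $S\setminus\Theta$ bounds a disk in $S\setminus\Theta_+$. By the connectedness just shown, this disk misses $\Theta$. This proves the claim.

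\smallskip
\emph{A cell decomposition of $M$.}
Take the following cells:
\begin{itemize}
\item[-] the vertices, edges and faces of $\Theta$ in $S$;
\item[-] the vertices of $\T$, and the gut blocks together with their plates and segments;
\item[-] the parts of the $I$--bundle $P$ lying over the vertices, edges and faces of the graph $\bdy R\cup\Lambda$ in $R$.
\end{itemize}
A plate shared by a gut block and a product block is subdivided by the cells of the third kind lying over $\bdy R$.

A $3$--cell of the third kind is an $I$--bundle over a polygon, hence a ball. Its two ends are faces of $\Theta_+$ or of $\Theta_-$, so they are unions of cells of $\Theta$. The same is true of the normal disks in the boundary of a gut block. The two ends need not be subdivided in the same way. Thus $M$ is obtained from finitely many balls, whose boundaries are tiled by polygons, by pairing polygons, and $S$ is a union of cells.

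We count the sides of all $2$--cells, with multiplicity. An edge of $\Theta$ is a side of at most two $2$--cells in $S$, and of at most one further $2$--cell on each side of $S$. There are $O(N^2)$ $2$--cells not in $S$, and each has at most three sides not in $S$. So the total is $O(N^4)$.

Triangulate each $2$--cell by coning its boundary to an interior point. Then triangulate each $3$--cell in the same way. Each triangle of the first step lies in at most two tetrahedra, so the resulting triangulation $\T'$ has $O(N^4)$ tetrahedra. If $S$ is closed, then the cells in $\bdy M$ are just the simplices of $\T$ in $\bdy M$, and we leave those triangles unsubdivided.
\end{proof}

The triangulation $\T'$ is not a subdivision of $\T$, and we make no claim about its position relative to $\T$. Only its combinatorial type is bounded.

There are $\exp(O(K\log K))$ combinatorial types of triangulations with at most $K$ tetrahedra, and each has at most $4K$ faces. So we have the following consequence.

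\begin{cor}\label{cor:count}
For any triangulation of $M$ with $n$ tetrahedra and any $b\ge1$, the two-sided normal surfaces $S$ with $\beta(S)\le b$ fall into at most $\exp\big(O((n+b)^4\log(n+b))\big)$ classes under homeomorphisms of $M$.
\end{cor}

\section{Heegaard genus}

The following is our main theorem.

\begin{thm}\label{thm:main}
There is an algorithm that computes the Heegaard genus of any compact, connected, orientable $3$--manifold, for any prescribed partition of its boundary components. In particular, there is an algorithm that computes the tunnel number of any link.
\end{thm}

We first describe the plan and prove two results needed for it.

\vspace{.125in}\noindent (Outline of Proof).
We may assume that $M$ is irreducible and $\bdy$--irreducible. A Heegaard surface of least genus is the amalgamation of a generalized splitting whose levels can be made normal. The usual approach is to bound the weights of these levels in the given triangulation, and this is where normal tori cause trouble. We do not bound the weights. Instead, Theorem \ref{thm:small} makes all the levels subcomplexes of some other triangulation of $M$ of polynomial size. We then search through all triangulations of that size, and use Theorem \ref{thm:homeo} to keep the triangulations of $M$.

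\begin{thm}\label{thm:smallGHS}
Suppose $M\ne S^3$ is a compact, connected, orientable, irreducible, $\bdy$--irreducible $3$--manifold having a triangulation with $n$ tetrahedra. Then every irreducible Heegaard surface of genus $g$ in $M$ is the amalgamation of a generalized Heegaard splitting whose levels are subcomplexes of a triangulation of $M$ with $O((n+g^2)^{16})$ tetrahedra.
\end{thm}

\begin{proof}
Take the generalized splitting given by Theorem \ref{thm:ST}. Let $F$ be the union of its thin levels and $S$ the union of its thick levels. Both are closed and two-sided, and $\beta(F)$ and $\beta(S)$ are $O(g^2)$.

Since $F$ is incompressible and has no sphere components, an ambient isotopy of the splitting makes $F$ normal. By Theorem \ref{thm:small}, $F$ is a subcomplex of a triangulation of $M$ with $O((n+g^2)^4)$ tetrahedra. After two barycentric subdivisions this triangulation is simplicial. Call it $\T_1$, and let $\T_2$ be its barycentric subdivision.

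Let $M'$ be $M$ cut along $F$. Its components are irreducible and $\bdy$--irreducible, and they are triangulated by $\T_1$ and by $\T_2$. In each of them, the component of $S$ is either a strongly irreducible Heegaard surface or an incompressible surface. By Theorem \ref{thm:RS} in the first case, and by Haken's theorem in the second, we may isotope $S$ in the interior of $M'$ to be normal in $\T_2$.

Now apply Theorem \ref{thm:small} to the closed normal surface $S$ in $M'$. It gives a triangulation of $M'$ with $O((n+g^2)^{16})$ tetrahedra that contains $S$ as a subcomplex and agrees with $\T_2$ on $\bdy M'$. Regluing along $F$ gives the required triangulation of $M$.
\end{proof}

\begin{lem}\label{lem:test}
Suppose $M$ is compact, connected, orientable, irreducible and $\bdy$--irreducible, with a partition of its boundary. Suppose we are given a triangulated, compact, orientable $3$--manifold $X$ and a sequence of disjoint closed surfaces that are subcomplexes of $X$. There is an algorithm to decide whether both of the following hold:
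\begin{enumerate}
\item[(i)] the sequence is a generalized Heegaard splitting of $X$;
\item[(ii)] some homeomorphism from $X$ to $M$ takes the resulting partition of $\bdy X$ to the given partition of $\bdy M$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), one checks directly that the surfaces have no sphere components and cut $X$ in the right order. It remains to test each complementary component $W$. It must have exactly one boundary component in a thick level, say of genus $h$. The other boundary components must have genera $h_1,\ldots,h_r$ with $\sum h_i\le h$. These numbers determine a compression body up to homeomorphism, and Theorem \ref{thm:homeo} decides whether $W$ is homeomorphic to it. If it is, then either $W$ is a product or only one boundary component has genus $h$. In both cases the component in the thick level is the positive boundary.

For (ii), first decide whether $X$ is homeomorphic to $M$. If it is, form $\widehat X$ and $\widehat M$ by taking the boundary connected sum with a solid torus at each component of $\bdy_1X$ and of $\bdy_1M$, respectively. A homeomorphism as in (ii) gives a homeomorphism from $\widehat X$ to $\widehat M$. Conversely, the characteristic compression body of the boundary is unique up to isotopy \cite{Bon}. Its complement in $\widehat M$ is a copy of $M$, and $\bdy_1M$ consists of the boundary components facing its non-product components. The same holds for $\widehat X$. So (ii) holds exactly when $\widehat X$ is homeomorphic to $\widehat M$, which Theorem \ref{thm:homeo} decides.
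\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Haken's lemma \cite{Hak-lemma}, Heegaard genus is additive under connected sum. By its analogue for disks \cite{CG}, the genus of an irreducible manifold is the sum of the genera of the pieces obtained by cutting along a complete system of compressing disks for the boundary, plus the first Betti number of the graph dual to this system. The pieces inherit partitions of their boundaries. These decompositions can be found algorithmically \cite{JT, JR-0eff}, and $S^3$ and $S^2\times S^1$ have genus zero and one. So we may assume that $M\neq S^3$ is irreducible and $\bdy$--irreducible.

Suppose $M$ is given by a triangulation with $n$ tetrahedra. The standard construction from the $1$--skeleton of the second barycentric subdivision gives a Heegaard surface of genus $O(n)$ for the given partition. A Heegaard surface of least genus is not a stabilization, so it is irreducible. By Theorem \ref{thm:smallGHS}, it is the amalgamation of a generalized splitting whose levels are subcomplexes of a triangulation with at most $K=Cn^{32}$ tetrahedra, where $C$ is an absolute constant.

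List all triangulations of compact, orientable $3$--manifolds with at most $K$ tetrahedra. In each, list all sequences of disjoint closed surfaces that are subcomplexes, in which every surface other than the first and the last is nonempty. This is a finite list. Using Lemma \ref{lem:test}, keep those entries that are generalized Heegaard splittings of $M$ for the given partition. For each of them, compute the genus of the amalgamation from \eqref{eq:amalg}.

Every number so obtained is the genus of a Heegaard surface for the given partition. By the preceding paragraphs, the least genus is among them. So their minimum is the Heegaard genus.
\end{proof}

The same argument gives an effective form of Waldhausen's conjecture.

\begin{thm}\label{thm:wald}
Suppose $M$ is a compact, connected, orientable, irreducible, $\bdy$--irreducible $3$--manifold having a triangulation with $n$ tetrahedra, and $g\ge 1$. Up to homeomorphisms of $M$, the number of Heegaard surfaces of genus $g$ is at most
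\[
\exp\big(O((n+g^2)^{16}\log(n+g))\big).
\]
Furthermore, there is an algorithm that produces a finite list of generalized Heegaard splittings such that every Heegaard surface of genus $g$ is, up to homeomorphism, obtained from a member of the list by amalgamation and stabilizations.
\end{thm}

\begin{proof}
The case of $S^3$ is Waldhausen's theorem \cite{Wal-S3}. Otherwise, a Heegaard surface of genus $g$ is determined up to isotopy by an irreducible Heegaard surface of genus at most $g$ from which it is obtained by stabilizations. That surface is determined by a generalized splitting as in Theorem \ref{thm:smallGHS}.

Such a splitting is described by a triangulation with at most $K=O((n+g^2)^{16})$ tetrahedra, together with a record of which level, if any, contains each face. There are $\exp(O(K\log K))$ such descriptions. Two splittings with the same description differ by a homeomorphism of $M$, and hence so do their amalgamations. The list is obtained by applying Lemma \ref{lem:test} to all descriptions, for each partition of $\bdy M$.
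\end{proof}

A closed hyperbolic $3$--manifold has a finite mapping class group \cite{GMT}. For such a manifold, Theorem \ref{thm:wald} therefore gives finiteness up to isotopy.

Two questions are left open. First, the list in Theorem \ref{thm:wald} may contain repetitions, and we do not show how to detect them. For non-Haken hyperbolic manifolds this was done by Colding, Gabai and Ketover \cite{CGK}. Second, we do not prove that bounding the Heegaard genus is in NP. However, in the irreducible, $\bdy$--irreducible case the certificate provided by Theorem \ref{thm:smallGHS} has polynomial size. Checking it takes polynomial time, apart from confirming that certain triangulated manifolds of polynomial size are homeomorphic.

\section{Essential surfaces and their boundary slopes}

By an \emph{essential surface} we mean a connected, two-sided, incompressible, $\bdy$--incompressible surface other than a sphere or a disk. In a hyperbolic manifold, Lackenby and Tsvietkova \cite{LT} bound the number of isotopy classes of essential surfaces of bounded Euler characteristic. In the presence of essential tori or annuli this number can be infinite, but we have the following.

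\begin{thm}\label{thm:essential}
Suppose $M$ is a compact, orientable, irreducible, $\bdy$--irreducible $3$--manifold having a triangulation with $n$ tetrahedra, and $k\ge1$. The essential surfaces $S$ with $\chi(S)\ge-k$ fall into at most $\exp\big(O((n+k)^4\log(n+k))\big)$ classes under homeomorphisms of $M$.
\end{thm}

\begin{proof}
Such a surface is isotopic to a normal surface and has $\beta(S)\le k+4$. Apply Corollary \ref{cor:count}.
\end{proof}

A \emph{boundary slope} of a surface is the isotopy class in $\bdy M$ of one of its boundary components. Jaco and Rubinstein \cite{JR-ann} prove the next statement for annular-efficient triangulations. That hypothesis is not needed.

\begin{thm}\label{thm:slopes}
Suppose $M\ne\mathbb B^3$ is a compact, connected, orientable, irreducible, $\bdy$--irreducible, an-annular $3$--manifold with nonempty boundary, and $\T$ is any triangulation of $M$. Then the connected normal surfaces in $\T$ with $\chi\ge-k$ have only finitely many boundary slopes.
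\end{thm}

\begin{proof}
If a connected normal surface is one-sided, then the frontier of its regular neighborhood is a connected, two-sided normal surface with the same boundary slopes and twice the Euler characteristic. So it is enough to consider two-sided surfaces with $\chi\ge-2k$. By Corollary \ref{cor:count}, these fall into finitely many classes under homeomorphisms of $M$.

By Johannson's theorem \cite[Corollary 27.6]{Joh-79}, the Dehn twists along essential tori and annuli generate a subgroup of finite index in the mapping class group of $M$. There are no essential annuli, and a twist along a torus is the identity on $\bdy M$. Hence every slope has a finite orbit under homeomorphisms of $M$, and each of the finitely many classes contributes finitely many slopes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDS} D. Bachman, R. Derby-Talbot and E. Sedgwick, \emph{Computing Heegaard genus is NP-hard}, in A Journey Through Discrete Mathematics, Springer, 2017.

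\bibitem{Bar} F. Baroni, \emph{Fibredness of $3$--manifolds is in NP}, arXiv:2606.23284.

\bibitem{Bon} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{CG} A. Casson and C. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. 27 (1987).

\bibitem{CGK} T. Colding, D. Gabai and D. Ketover, \emph{On the classification of Heegaard splittings}, Duke Math. J. 167 (2018).

\bibitem{EW} J. Erickson and K. Whittlesey, \emph{Greedy optimal homotopy and homology generators}, Proc. 16th ACM--SIAM Symposium on Discrete Algorithms, 2005.

\bibitem{FHS} M. Freedman, J. Hass and P. Scott, \emph{Closed geodesics on surfaces}, Bull. London Math. Soc. 14 (1982).

\bibitem{GMT} D. Gabai, R. Meyerhoff and N. Thurston, \emph{Homotopy hyperbolic $3$--manifolds are hyperbolic}, Ann. of Math. 157 (2003).

\bibitem{Hak-normal} W. Haken, \emph{Theorie der Normalfl\"achen}, Acta Math. 105 (1961).

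\bibitem{Hak-lemma} W. Haken, \emph{Some results on surfaces in $3$--manifolds}, in Studies in Modern Topology, Math. Assoc. Amer., 1968.

\bibitem{JR-0eff} W. Jaco and J. H. Rubinstein, \emph{$0$--efficient triangulations of $3$--manifolds}, J. Differential Geom. 65 (2003).

\bibitem{JR-ann} W. Jaco and J. H. Rubinstein, \emph{Annular-efficient triangulations of $3$--manifolds}, arXiv preprint, 2011.

\bibitem{JT} W. Jaco and J. Tollefson, \emph{Algorithms for the complete decomposition of a closed $3$--manifold}, Illinois J. Math. 39 (1995).

\bibitem{Joh-79} K. Johannson, \emph{Homotopy equivalences of $3$--manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem{Joh-bull} K. Johannson, \emph{Heegaard surfaces in Haken $3$--manifolds}, Bull. Amer. Math. Soc. 23 (1990).

\bibitem{Joh-book} K. Johannson, \emph{Topology and combinatorics of $3$--manifolds}, Lecture Notes in Math. 1599, Springer, 1995.

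\bibitem{Kup} G. Kuperberg, \emph{Algorithmic homeomorphism of $3$--manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019).

\bibitem{Lac-genus} M. Lackenby, \emph{An algorithm to determine the Heegaard genus of simple $3$--manifolds}, Algebr. Geom. Topol. 8 (2008).

\bibitem{Lac-comp} M. Lackenby, \emph{The crossing number of composite knots}, J. Topol. 2 (2009).

\bibitem{Lac-survey} M. Lackenby, \emph{Algorithms in $3$--manifold theory}, Surveys in Differential Geometry 25, International Press.

\bibitem{LS} M. Lackenby and S. Schleimer, \emph{Recognising elliptic manifolds}, Comment. Math. Helv. 101 (2026), 1--45.

\bibitem{LT} M. Lackenby and A. Tsvietkova, \emph{Polynomially many surfaces of fixed Euler characteristic in a hyperbolic $3$--manifold}, arXiv:2603.03716.

\bibitem{Li-wald} T. Li, \emph{Heegaard surfaces and measured laminations, I: the Waldhausen conjecture}, Invent. Math. 167 (2007).

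\bibitem{Li-alg} T. Li, \emph{An algorithm to determine the Heegaard genus of a $3$--manifold}, Geom. Topol. 15 (2011).

\bibitem{Mat} S. Matveev, \emph{Algorithmic topology and classification of $3$--manifolds}, second edition, Springer, 2007.

\bibitem{Rub} J. H. Rubinstein, \emph{Polyhedral minimal surfaces, Heegaard splittings and decision problems for $3$--dimensional manifolds}, in Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem{SSS} M. Scharlemann, J. Schultens and T. Saito, \emph{Lecture notes on generalized Heegaard splittings}, World Scientific, 2016.

\bibitem{ST} M. Scharlemann and A. Thompson, \emph{Thin position for $3$--manifolds}, Contemp. Math. 164 (1994).

\bibitem{Sto} M. Stocking, \emph{Almost normal surfaces in $3$--manifolds}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem{Wal-S3} F. Waldhausen, \emph{Heegaard-Zerlegungen der $3$--Sph\"are}, Topology 7 (1968).

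\bibitem{Wal-problems} F. Waldhausen, \emph{Some problems on $3$--manifolds}, Proc. Sympos. Pure Math. 32, part 2 (1978).

\end{thebibliography}

\end{document}
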